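\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\x}{\mathbf{x}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Knot surgery remembers Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum annular homology assigns the Jones polynomial of a knot $K$ to the torus $S^1\times K$. We show that this information survives when the torus is blown up at a point, although the topological type of the torus then no longer depends on $K$. As a consequence, the manifolds obtained from the fishtail neighborhood by Fintushel--Stern knot surgery are all homeomorphic, while the smooth structure determines the integral Khovanov homology and all colored Jones polynomials of the knot, up to mirror image. In particular, every nontrivial knot gives an exotic smooth structure. The proof extends Khovanov's cobordism maps to connected summands of $\#^k\CP$ and applies them in an infinite cyclic cover.
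\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Khovanov homology \cite{Kh} categorifies the Jones polynomial, and it comes with maps induced by surfaces in four dimensions. These maps are sensitive to smooth structures. They distinguish topologically isotopic surfaces with boundary in the $4$-ball \cite{HS}. Through the skein lasagna modules of Morrison--Walker--Wedrich \cite{MWW}, they also distinguish certain homeomorphic $4$-manifolds with boundary \cite{RW,Na}. Closed surfaces have been harder to reach: the number assigned to a closed connected surface in $S^4$ depends only on its genus \cite{Ra,Ta}.

\subsection{Closed surfaces in annular homology}

The quantum annular homology of Beliakova--Putyra--Wehrli \cite{BPW} does give nontrivial invariants of closed surfaces. A closed surface in $S^1\times\mathbb R^3$ can be cut open to a cobordism from a link to itself, and its invariant is the graded Lefschetz trace of the induced map on Khovanov homology. For the torus $S^1\times K$ this is the Jones polynomial of $K$. Akhmechet--Krushkal--Willis \cite{AKW} lifted this evaluation to maps of spectra.

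These examples say nothing about smooth structures, because the group of $K$ is already visible in the complement of $S^1\times K$. The starting point of this paper is that a single blow-up erases the topological information and preserves the quantum information. Let $\ell\subset\CP$ be a line. For a knot $K\subset S^3$, consider the connected sum of pairs
\[
(X,T_K)=(S^1\times S^3,\;S^1\times K)\;\#\;(\CP,\ell).
\]
Thus $T_K$ is a torus in a closed $4$-manifold $X$ which does not depend on $K$. Our main result is the following.

\begin{theorem}\label{thm:tori}
The pairs $(X,T_K)$ are homeomorphic for all knots $K$. Suppose $(X,T_K)$ and $(X,T_{K'})$ are diffeomorphic. Then, after replacing $K'$ by its mirror image if necessary:
\begin{enumerate}
\item $Kh(K;\Z)\cong Kh(K';\Z)$ as bigraded groups;
\item for every $m\geq2$ and every field, the $m$-colored Khovanov homologies of $K$ and $K'$ are isomorphic up to an overall grading shift.
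\end{enumerate}
In particular, $K$ and $K'$ have the same Jones polynomial and the same colored Jones polynomials.
\end{theorem}

The mirror image cannot be avoided, since reflecting both factors of $S^1\times S^3$ identifies the pair for $K$ with the pair for its mirror. Statements (1) and (2) are proved in Section \ref{sec:cover}, without gauge theory or Floer homology. The topological statement is proved in Section \ref{sec:fishtail}.

\subsection{Knot surgery}

Let $E_K$ be the exterior of $K$. Let $N_K$ be obtained from $S^1\times E_K$ by attaching a $2$-handle along a meridian of $K$, with framing $-1$ relative to the product framing in the boundary $3$-torus. For the unknot $U$, the manifold $N_U$ is the \emph{fishtail neighborhood}, a neighborhood of a nodal fiber in an elliptic surface. In general $N_K$ is obtained from it by knot surgery \cite{FS} along a regular fiber.

Fintushel and Stern showed that knot surgery multiplies the Seiberg--Witten invariant by the Alexander polynomial of $K$. It is a long-standing question how much more of the knot is retained by the smooth structure. For the fishtail we obtain the following answer.

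\begin{theorem}\label{thm:fishtail}
The manifolds $N_K$ are homeomorphic for all knots $K$. If $N_K$ is diffeomorphic to $N_{K'}$, then $K$ and $K'$ satisfy the conclusions of Theorem \ref{thm:tori}.
\end{theorem}

\begin{corollary}\label{cor:examples}
\begin{enumerate}
\item For every nontrivial knot $K$, the manifold $N_K$ is an exotic copy of the fishtail neighborhood.
\item The square knot and the granny knot give different smooth structures.
\item There are infinitely many knots with isomorphic knot Floer homology for which the $N_K$ are pairwise non-diffeomorphic.
\end{enumerate}
\end{corollary}

The same tori give exotic closed surfaces in a closed simply connected manifold.

\begin{corollary}\label{cor:links}
To each knot $K$ one can associate a link $\Lambda_K\subset\CP$, consisting of a sphere and a torus, such that all the $\Lambda_K$ are topologically isotopic, while a diffeomorphism $(\CP,\Lambda_K)\cong(\CP,\Lambda_{K'})$ implies the conclusions of Theorem \ref{thm:tori}.
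\end{corollary}

Exotic fishtails were first found by Akbulut \cite{Ak}. The closest earlier result is due to Levine--Lidman--Piccirillo \cite{LLP}. Using a Heegaard Floer invariant of cross-sections, they showed that knot surgery along Alexander polynomial one knots can change the smooth structure of certain closed $4$-manifolds. To our knowledge, no earlier result shows that a smooth structure produced by knot surgery determines the Jones polynomial.

\subsection{Further results and questions}

Theorem \ref{thm:tori} comes from an invariant of closed surfaces in
\[
X_k=(S^1\times S^3)\,\#\,\#^k\CP .
\]
Let $\Sigma\subset X_k$ be a closed oriented surface whose class in $H_2(X_k)=\Z^k$ has entries in $\{0,\pm1\}$, and let $L$ be its transverse intersection with $\{pt\}\times S^3$. Over any field, we associate to the cut-open surface an endomorphism $\Theta$ of $Kh(L)$. Write $Kh^\infty(\Sigma)=\bigcap_r\operatorname{im}\Theta^r$.

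\begin{theorem}\label{thm:closed}
Up to a shift of quantum grading and a rescaling of $\Theta$, the bigraded vector space $Kh^\infty(\Sigma)$ with its automorphism $\Theta$ is an invariant of the oriented pair $(X_k,\Sigma)$ under diffeomorphisms acting trivially on $H^1(X_k)$. For $\Sigma=T_K$ it is $Kh(K)$ with the identity map.
\end{theorem}

For $k=0$, the graded Lefschetz trace of $\Theta$ is the quantum annular evaluation of \cite{BPW}. So Theorem \ref{thm:closed} extends that invariant over blow-ups, up to a scalar and a power of the variable $\q$.

Maps for cobordisms in $\#^k\CP$ were constructed by Ren--Willis \cite{RW}, building on \cite{MMSW} and on Ren's theorem about torus links \cite{Re}. That theorem is also our main computational input. Comparing cross-sections in an infinite cyclic cover is a familiar idea in gauge theory; see \cite{LRS,LLP}. The difficulty in combining the two is that a $3$-sphere cuts $\#^k\CP$ into pieces which are not known to be standard. A key point of this paper is that the cobordism maps have an intrinsic description, as leading terms of skein lasagna modules. Leading terms pass to tensor factors, so the maps are defined on these pieces as well (Theorem \ref{thm:maps}).

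We conclude with two questions. First, does $N_K$ determine $K$ up to mirror image? Our method needs a nonzero class in $H^1$, so it does not address the corresponding question for the $K3$ surface. Second, in the spirit of \cite{AKW}, does $N_K$ determine the Khovanov stable homotopy type of $K$? To answer this along the present lines, one would need spectrum-level substitutes for the classes constructed in Section \ref{sec:generators}.

\section{Skein Lasagna Modules}

This section recalls the skein lasagna modules of closed $4$-manifolds and introduces their leading terms.

\subsection{Conventions}

Manifolds and surfaces are smooth and oriented unless stated otherwise. We use Khovanov's gradings. A cobordism $\Sigma$ induces a map of bidegree $(0,\chi(\Sigma))$, and the unknot has generators $1$ and $\mathsf X$ in quantum degrees $1$ and $-1$. We use the sign-corrected version of the theory \cite{Bl}, which is functorial for cobordisms in $S^3\times I$ by \cite[Theorem 1.1]{MWW}. Coefficients are in a field $\F$ unless indicated, and tensor products follow the Koszul sign rule.

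The mirror image of $L$ is denoted $\overline L$. We have $Kh(\overline L)=Kh(L)^*$, and turning a cobordism around transposes its map. A dot on a surface denotes $\mathsf X$, normalized so that a dotted sphere evaluates to $1$. The \emph{neck-cutting relation} then says that a surface with a compressing disk equals the sum of two copies of the compressed surface, with a dot on one side of the disk or on the other.

\subsection{Fillings and connected sums}

Let $Z$ be a closed connected $4$-manifold. A \emph{filling} of $Z$ consists of:
\begin{itemize}
\item finitely many disjoint $4$-balls $B_i\subset Z$, called input balls;
\item a compact surface $\Sigma$, properly embedded in the complement of their interiors;
\item labels $v_i\in Kh(\Sigma\cap\partial B_i)$.
\end{itemize}
Its bidegree is the sum of the bidegrees of the labels and $(0,\chi(\Sigma))$.

The part of a filling inside a larger ball $B$ evaluates to an element of $Kh(\Sigma\cap\partial B)$ \cite[Theorem 5.2]{MWW}. The \emph{skein lasagna module} $\Sk(Z)$ is spanned by fillings, modulo isotopy, multilinearity in the labels, and the relation which replaces the part inside such a ball $B$ by its evaluation. It splits according to the homology class of the surface:
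\[
\Sk(Z)=\bigoplus_{\alpha\in H_2(Z)}\Sk(Z;\alpha).
\]
Evaluation identifies $\Sk(S^4)$ with $\F$ in bidegree $(0,0)$. In \cite{MWW,MN}, links and surfaces are framed. Framings affect only grading shifts, and we omit them.

\begin{lemma}[{\cite[Theorem 1.4 and Section 7]{MN}}]\label{lem:cut}
Disjoint union of fillings is an isomorphism
\[
\Sk(Z_1;\alpha_1)\otimes\Sk(Z_2;\alpha_2)\cong\Sk(Z_1\#Z_2;\alpha_1+\alpha_2).
\]
Suppose the connected sum sphere $Y$ misses the input balls of a filling and cuts it transversely, along a link $L$, into parts $F_1$ and $F_2$. Then the inverse sends this filling to
\begin{equation}\label{eq:cut}
\sum_e\,[F_1;e^*]\otimes[F_2;e].
\end{equation}
Here $e$ runs over a homogeneous basis of $Kh(L)$, and $e^*$ and $e$ label the two balls that cap off $Y$.
\end{lemma}

\begin{proof}
We recall the argument, which makes no use of framings. Since turning a cobordism around transposes its map, \eqref{eq:cut} is unchanged when $Y$ is moved to a parallel copy. Every relation is a composite of relations supported in small balls, and each of these misses some parallel copy of $Y$. So \eqref{eq:cut} is well defined, and it is a left inverse to disjoint union. It is also a right inverse. Indeed, near $Y$ the surface is $L\times I$, which lies in a $4$-ball and evaluates there to $\sum e^*\otimes e$.
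\end{proof}

\subsection{Leading lines}

For an integer $m\geq0$, let $\prec_m$ be the order on bidegrees $(i,j)$ obtained by comparing the pairs
\[
\big(i-m(j-i),\,-j\big)
\]
lexicographically. It is a total order, compatible with addition. A bigraded vector space $V$ \emph{has a leading line} for $\prec_m$ if there is a bidegree $d$ such that $\dim V_d=1$ and $V_e=0$ for all $e\succ_m d$. We call $d$ the leading bidegree.

\begin{lemma}\label{lem:lead}
A tensor product $V\otimes W$ has a leading line if and only if both $V$ and $W$ do. In that case its leading line is the tensor product of theirs.
\end{lemma}

\begin{proof}
Suppose $V\otimes W$ has leading bidegree $d$. Write $d=e+e'$ with $V_e\neq0$ and $W_{e'}\neq0$. If $V_f\neq0$, then $f+e'\preceq_m d$, so $f\preceq_m e$. Similarly $e'$ is the largest bidegree occurring in $W$. Hence $(V\otimes W)_d=V_e\otimes W_{e'}$, and both factors are lines. The converse is immediate.
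\end{proof}

\section{Blowing Down}

In this section we find the leading lines for $P_k=\#^k\CP$, where $P_0=S^4$. They are detected by a functional which blows down fillings. The functional is of the kind used in \cite{RW}. We construct it in detail, since we need it over every field and with integral labels.

\subsection{Torus links}

Fix a line $\ell_\infty\subset\CP$ and a tubular neighborhood $\nu$ whose complement is a round ball in $\mathbb C^2$. A \emph{configuration} $\x$ of type $(p,q)$ consists of $p$ positive and $q$ negative points on $\ell_\infty$. Throughout this section,
\[
n=p+q,\qquad m=|p-q|.
\]
The Hopf fibers over $\x$ form a link $T(\x)$ in the boundary of the ball. It is the positive torus link $T(n,n)$ with $q$ components reversed, and we also denote it by $T_{p,q}$.

Let $\delta$ be an arc joining two points of $\x$ of opposite signs and missing the others, and let $\x'$ be $\x$ with these two points removed. The fibers over $\delta$ form an annulus. This annulus gives a cobordism from $T(\x')$ to $T(\x)$.

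\begin{theorem}[{Ren \cite[Theorem 2.1]{Re}; see also \cite[Section 6]{RW}}]\label{thm:ren}
\begin{enumerate}
\item If $Kh^{i,j}(T_{n,0};\Z)\neq0$, there is an integer $\mu$ with $0\leq\mu\leq n$ and $\mu\equiv n\pmod 2$ such that
\[
i\leq\tfrac12(n^2-\mu^2),\qquad j-i\geq n^2-n-\mu .
\]
\item The group $Kh^{0,\,m^2-m-n}(T_{p,q};\Z)$ is infinite cyclic. The annulus with one dot maps it isomorphically onto the corresponding group of $T_{p+1,q+1}$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:toruslead}
Over any field, $Kh(T_{p,q})$ has a leading line for $\prec_m$, in bidegree $(0,m^2-m-n)$. If $m=1$, this is also a leading line for $\prec_0$. The integral homology vanishes in all larger bidegrees.
\end{lemma}

\begin{proof}
Suppose the integral homology of $T_{p,q}$ is nonzero in bidegree $(0,m^2-m-n)+(a,b)$. Reversing $q$ components lowers bidegrees by $(2pq,6pq)$. So Theorem \ref{thm:ren}(1) gives
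\[
a\leq\tfrac12(m^2-\mu^2),\qquad b-a\geq m-\mu,
\]
and therefore
\[
a-m(b-a)\leq-\tfrac12(m-\mu)^2\leq0 .
\]
If equality holds throughout, then $\mu=m$ and $a=0$, so $b\geq0$. Thus $(a,b)\preceq_m(0,0)$.

If $m=1$, then $\mu$ is odd. So $a\leq0$, and $a=0$ forces $\mu=1$ and $b\geq0$. Thus $(a,b)\preceq_0(0,0)$ as well.

Homology over a field in bidegree $(i,j)$ comes from integral homology in bidegrees $(i,j)$ and $(i+1,j)$, and the latter is the larger one in each of our orders. The claim now follows from Theorem \ref{thm:ren}(2).
\end{proof}

\subsection{Choosing generators}\label{sec:generators}

By Lemma \ref{lem:toruslead} and duality,
\[
G(\x)=Kh^{0,\,n+m-m^2}\big(\overline{T(\x)};\Z\big)
\]
is infinite cyclic. Over every field, its generator pairs nontrivially with the leading line of $Kh(T(\x))$. Turning the annulus over $\delta$ around gives a map
\[
\Psi_\delta\colon Kh\big(\overline{T(\x)};\Z\big)\to Kh\big(\overline{T(\x')};\Z\big).
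\]
Let $\Psi^\bullet_\delta$ be the map of the dotted annulus. By Theorem \ref{thm:ren}(2), $\Psi^\bullet_\delta$ restricts to an isomorphism $G(\x)\to G(\x')$. The map $\Psi_\delta$ vanishes on $G(\x)$, since it lands two quantum degrees above $G(\x')$, where the homology is zero.

\begin{lemma}\label{lem:generators}
There are generators $z(\x)\in G(\x)$ which are preserved by isotopies of configurations and satisfy
\[
\Psi^\bullet_\delta\, z(\x)=z(\x'),\qquad \Psi_\delta\, z(\x)=0 .
\]
For the empty configuration, and for a configuration with one point, $z(\x)=1$.
\end{lemma}

\begin{proof}
The groups $G(\x)$ form a local system on the space of configurations of type $(p,q)$. We first show that its monodromy, which takes values in $\{\pm1\}$, is trivial.

The fundamental group of this space is generated by twists of three kinds: full twists of two points of opposite signs, half twists of two positive points, and half twists of two negative points. Two twists of the same kind are conjugate. The isomorphism $\Psi_\delta^\bullet$ commutes with twists supported away from $\delta$, so we may add pairs of points and assume that $p,q\geq2$.

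The Hopf fibration is trivial over a disk $D\subset\ell_\infty$. A tangle $t\subset D\times I$ therefore gives a cobordism $S^1\times t$, and isotopic tangles give isotopic cobordisms. A cap composed with a full twist of its endpoints is isotopic to the cap. Since $\Psi^\bullet_\delta$ is injective on $G(\x)$, a full twist of two points of opposite signs acts by $+1$.

Next take three points in $D$ with alternating signs. Let $t$ and $t'$ be the crossingless tangles from three points to one which cap off the first two and the last two points, respectively. Write $\Psi^\bullet_t$ and $\Psi^\bullet_{t'}$ for their dotted annulus maps. Let $\Pi$ be the cobordism which is $t$ over one half of $S^1$ and $t'$ over the other half, with a saddle at each transition. Shrinking either half shows that $\Pi$ is obtained from $S^1\times t$, and also from $S^1\times t'$, by tubing the annulus to the through cylinder. Undotted annuli vanish on $G(\x)$, so neck-cutting gives
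\[
\Psi^\bullet_t=\Pi=\Psi^\bullet_{t'}\quad\text{on } G(\x).
\]
The braid $\Delta=\sigma_1\sigma_2\sigma_1$ followed by $t'$ is isotopic to $t$. Hence $\Delta$ acts by $+1$. Now write $\Delta=\sigma_1^2\cdot(\sigma_1^{-1}\sigma_2\sigma_1)$. The first factor is a full twist of points of opposite signs, and the second is a half twist of the two outer points. So the half twists act by $+1$, and the monodromy is trivial.

Choose isotopy-invariant generators for the types $(m,0)$ and $(0,m)$, taking $1$ when $m\leq1$. Define the others inductively by $\Psi^\bullet_\delta z(\x)=z(\x')$. This is consistent because all pairs $(\x,\delta)$ of a given type are isotopic.
\end{proof}

\subsection{The blow-down functional}

Choose a line $\ell_\infty$ in each summand of $P_k$. Given a filling $F$, move its input balls off these lines and make its surface transverse to them. Let $\x_1,\dots,\x_k$ be the resulting configurations of intersection points. Remove thin tubular neighborhoods of the lines, and glue in input balls labelled $z(\x_1),\dots,z(\x_k)$. The result is a filling of $S^4$. Let $\lambda(F)\in\F$ be its evaluation.

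\begin{proposition}\label{prop:lambda}
The rule $\lambda$ is a well-defined functional on $\Sk(P_k)$. On $\Sk(P_k;\alpha)$ it is supported in bidegree $\big(0,\sum_s(\alpha_s^2-|\alpha_s|)\big)$.
\end{proposition}

\begin{proof}
Input balls, and the balls in which relations are applied, can be shrunk towards points. They can therefore be kept away from the lines throughout any isotopy. Relations applied away from the lines do not change $\lambda$, so it remains to consider a generic isotopy of the surface.

While the surface stays transverse to the lines, $\lambda$ is constant by the isotopy invariance in Lemma \ref{lem:generators}. At finitely many moments, a finger move creates or cancels two intersection points of opposite signs, joined by a short arc $\delta$. Outside the neighborhood of the line, the surface with the extra points is obtained from the other one by adding the annulus over $\delta$ and tubing it to the surface. Cut this tube, and absorb the annulus into the new input ball. The term with the dot on the annulus has label $\Psi^\bullet_\delta z(\x)=z(\x')$, and the other term has label $\Psi_\delta z(\x)=0$. So $\lambda$ is unchanged.

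Blowing down one line removes $n$ disks and adds a label of bidegree $(0,n+m-m^2)$, where $m=|\alpha_s|$. This gives the statement about degrees.
\end{proof}

Call a class $\alpha\in H_2(P_k)=\Z^k$ \emph{small} if its entries lie in $\{0,\pm1\}$. For $m\geq2$, call it \emph{$m$-uniform} if its entries lie in $\{\pm m\}$. From now on we use the order $\prec_0$ for small classes and the order $\prec_m$ for $m$-uniform classes.

\begin{proposition}\label{prop:standard}
If $\alpha$ is small or $m$-uniform, then $\Sk(P_k;\alpha)$ has a leading line, and $\lambda$ is nonzero on it. If $\alpha$ is small, the leading bidegree is $(0,0)$.
\end{proposition}

\begin{proof}
The functional $\lambda$ is multiplicative under disjoint union. By Lemmas \ref{lem:cut} and \ref{lem:lead}, it suffices to treat $k=1$.

Any filling of $\CP$ is equivalent to one with a single input ball, the complement of $\nu$, whose surface consists of $n$ normal disks of $\ell_\infty$. So $\Sk(\CP;\alpha)$ is a quotient of the sum of the spaces $Kh(T_{p,q})$ with $p-q=\alpha$, each shifted by $(0,n)$. By Lemma \ref{lem:toruslead}, it vanishes in bidegrees larger than $(0,\alpha^2-|\alpha|)$. In that bidegree it is spanned by the images $g_{p,q}$ of generators of the leading lines.

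Add a small dotted sphere to $g_{p,q}$, positioned as the union of an annulus over an arc $\delta$ and two normal disks. This does not change its class. By Theorem \ref{thm:ren}(2), the result is a nonzero multiple of $g_{p+1,q+1}$. So the $g_{p,q}$ span a space of dimension at most one. Finally, $\lambda(g_{p,q})$ is the pairing of a generator of the leading line with $z(\x)$, which is nonzero.
\end{proof}

\section{Maps Induced by Cobordisms in Blow-ups}

We now pass to connected summands of $P_k$. These are not assumed to be diffeomorphic to any $P_{k'}$.

\subsection{Admissible pairs}

\begin{definition}
Let $Z$ be a closed connected $4$-manifold and let $\alpha\in H_2(Z)$. The pair $(Z,\alpha)$ is \emph{small} (respectively, \emph{$m$-uniform}) if there are a pair $(Z',\alpha')$ and an orientation-preserving diffeomorphism $Z\#Z'\cong P_k$ which carries $\alpha+\alpha'$ to a small (respectively, $m$-uniform) class. In either case we call the pair \emph{admissible}.
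\end{definition}

A connected summand of an admissible pair is admissible of the same kind.

\begin{lemma}\label{lem:admissible}
If $(Z,\alpha)$ is admissible, then $\Sk(Z;\alpha)$ has a leading line. If it is small, then the leading bidegree is $(0,0)$, and the functional
\[
\Sk(Z;\alpha)\to\F,\qquad F\mapsto\lambda(F\sqcup\varnothing),
\]
is the projection onto the leading line, up to a nonzero scalar. Here $\varnothing$ is the empty filling of $Z'$.
\end{lemma}

\begin{proof}
The first statement follows from Proposition \ref{prop:standard} and Lemmas \ref{lem:cut} and \ref{lem:lead}.

Suppose the pair is small. The product $\Sk(Z;0)\otimes\Sk(Z';0)=\Sk(P_k;0)$ has leading bidegree $(0,0)$. Since $\lambda(\varnothing)=1$, the empty filling is nonzero in each factor. The leading bidegrees of the two factors are therefore both $\succeq_0(0,0)$, and they add up to $(0,0)$. So both are $(0,0)$, and $\varnothing$ spans the leading line of $\Sk(Z';0)$.

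The splitting $H_2(P_k)=H_2(Z)\oplus H_2(Z')$ is orthogonal for a positive definite form. Each standard basis vector has square one, so it lies in one of the summands. Hence $\alpha$ itself is a small class in $H_2(P_k)$. Now apply Proposition \ref{prop:standard} and Lemma \ref{lem:lead} to
\[
\Sk(Z;\alpha)\otimes\Sk(Z';0)=\Sk(P_k;\alpha).\qedhere
\]
\end{proof}

\subsection{The cobordism maps}

Remove two open balls from $Z$, and let $\Sigma$ be a cobordism in the complement, from a link $L_0$ in one boundary sphere to a link $L_1$ in the other. It has a class $[\Sigma]\in H_2(Z)$. We call $\Sigma$ admissible, small or $m$-uniform if the pair $(Z,[\Sigma])$ is.

Labelling the two balls by $v\in Kh(L_0)$ and $w\in Kh(L_1)^*$ gives a filling $[\Sigma;v,w]$. Suppose $\Sigma$ is admissible. Let $\varphi$ be the projection of $\Sk(Z;[\Sigma])$ onto its leading line, and identify this line with $\F$. Define
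\[
Kh(\Sigma)\colon Kh(L_0)\to Kh(L_1),\qquad \langle Kh(\Sigma)v,w\rangle=\varphi[\Sigma;v,w].
\]
We write $\doteq$ for equality up to a nonzero scalar.

\begin{theorem}\label{thm:maps}
The map $Kh(\Sigma)$ is homogeneous and well defined up to a nonzero scalar. It has the following properties.
\begin{enumerate}
\item It is natural under orientation-preserving diffeomorphisms.
\item If a composite $\Sigma_2\circ\Sigma_1$ is admissible, then $Kh(\Sigma_2\circ\Sigma_1)\doteq Kh(\Sigma_2)\,Kh(\Sigma_1)$.
\item If $\Sigma$ is small, there is a chain map of integral Khovanov complexes, of bidegree $(0,\chi(\Sigma))$, which induces $Kh(\Sigma)$ over every field.
\end{enumerate}
\end{theorem}

\begin{proof}
The leading line is determined by the bigraded vector space $\Sk(Z;[\Sigma])$, with no further choices. This gives the first statement and (1).

For (2), the ambient manifold is $Z_1\#Z_2$. By Lemma \ref{lem:lead}, $\varphi\doteq\varphi_1\otimes\varphi_2$. Apply this functional to the cutting formula
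\[
[\Sigma_2\circ\Sigma_1;v,w]=\sum_e\,[\Sigma_1;v,e^*]\otimes[\Sigma_2;e,w].
\]

For (3), fix a diffeomorphism $Z\#Z'\cong P_k$ as in the definition, and regard $\Sigma$ as a surface in $P_k$. By Lemma \ref{lem:admissible}, we may take $\varphi=\lambda$ over every field. Blowing down turns $\Sigma$ into an ordinary link cobordism
\[
L_0\sqcup\overline{T(\x_1)}\sqcup\dots\sqcup\overline{T(\x_k)}\longrightarrow L_1 .
\]
The required map is its chain map, evaluated on integral cycles representing the classes $z(\x_s)$. The degrees of these cycles cancel the Euler characteristic of the removed disks.
\end{proof}

\subsection{Blowing up a cylinder}\label{sec:cylinder}

Let $K^m_f$ be the $f$-framed $m$-cable of a knot $K$, with parallel orientations. It is turned into $K^m_{f-1}$ by inserting a negative full twist. The oriented resolution of this twist spans a subcomplex, which gives a homogeneous map
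\[
\iota\colon Kh(K^m_f)\to Kh(K^m_{f-1}).
\]
Shift the gradings so that these maps preserve bidegree. The colimit as $f\to-\infty$ is the \emph{$m$-colored Khovanov homology} of $K$. By Rozansky \cite{Ro}, it agrees with the homology defined by the categorified Jones--Wenzl projector \cite{CK}. It is finite-dimensional in each quantum degree. Up to a signed monomial, its graded Euler characteristic is the colored Jones polynomial $J_m(K)$ of the $(m+1)$-dimensional representation.

\begin{proposition}\label{prop:cylinder}
Let $C=(K\times I)\#\ell\subset(S^3\times I)\#\CP$, with either orientation of $\ell$. Then $Kh(C)\doteq\id$. If $C^m$ consists of $m\geq2$ parallel copies of $C$, starting at $K^m_f$, then $Kh(C^m)\doteq\iota$.
\end{proposition}

\begin{proof}
We compute with $\lambda$, using Proposition \ref{prop:standard}. The surface $C$ meets $\ell_\infty$ once. Blowing down gives $K\times I$ with a small disk removed, and the new boundary component is labelled $1$. This label is the class of a disk, so $Kh(C)\doteq\id$.

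Blowing down $C^m$ gives the $m$-cable of the same pair of pants, in which the new unknotted boundary component has framing $-1$. This cable consists of $m$ saddles, which merge $\overline{T_{m,0}}$ into $K^m_f$ as a negative full twist. The label $z$ has bidegree $(0,2m-m^2)$. In the standard diagram of $\overline{T_{m,0}}$, the chain group in this bidegree is generated by the oriented resolution with every circle labelled $1$. Merging a circle labelled $1$ into a strand is the identity map. So the induced map is $\pm\iota$.
\end{proof}

\section{Passing to the Infinite Cyclic Cover}\label{sec:cover}

In this section we prove Theorem \ref{thm:closed} and the smooth part of Theorem \ref{thm:tori}.

\subsection{Cross-sections}

Let $\Sigma\subset X_k$ be a closed surface with small homology class $\alpha$. A \emph{cross-section} is an embedded $3$-sphere $Y\subset X_k$ which is transverse to $\Sigma$ and homologous to $\{pt\}\times S^3$. We call it \emph{standard} if it is of the form $\{pt\}\times S^3$, away from the summands $\CP$.

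Let $\widetilde X$ be the infinite cyclic cover of $X_k$, and let $\widetilde\Sigma$ be the preimage of $\Sigma$. Each lift of a cross-section separates the two ends of $\widetilde X$. For two such lifts, write $A<B$ if they are disjoint and $B$ lies on the positive side of $A$. In this case the part of $\widetilde\Sigma$ between $A$ and $B$ is a cobordism.

This cobordism is small. Indeed, the region between $A$ and $B$ is contained in the region between two lifts of a standard cross-section. The latter is $P_{rk}$ with two balls removed, for some $r$, and in it $\widetilde\Sigma$ has class $(\alpha,\dots,\alpha)$. Theorem \ref{thm:maps} therefore gives maps
\[
f_{A,B}\colon Kh(A\cap\widetilde\Sigma)\to Kh(B\cap\widetilde\Sigma),\qquad
f_{B,C}\,f_{A,B}\doteq f_{A,C}.
\]
Up to scalars, they are invariant under deck transformations.

Let $Y_r$, for $r\in\Z$, be the consecutive lifts of a cross-section $Y$. Define
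\[
\Theta_Y=f_{Y_0,Y_1}\colon Kh(Y\cap\Sigma)\to Kh(Y\cap\Sigma).
\]
For a standard cross-section this is the map $\Theta$ of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Let $Y$ and $Y'$ be two cross-sections. Number their lifts, and choose $r$, so that $Y_0<Y'_0<Y_r$. Put
\[
f=f_{Y_0,Y'_0},\qquad g=f_{Y'_0,Y_r}.
\]
The composition law and invariance under deck transformations give
\begin{equation}\label{eq:shift}
gf\doteq\Theta_Y^r,\qquad fg\doteq\Theta_{Y'}^r,\qquad f\,\Theta_Y\doteq\Theta_{Y'}\,f .
\end{equation}
For the last relation, note that both sides are $f_{Y_{-1},Y'_0}$ up to a scalar.

It follows that $f$ restricts to an isomorphism $\bigcap_s\operatorname{im}\Theta_Y^s\to\bigcap_s\operatorname{im}\Theta_{Y'}^s$, which intertwines $\Theta_Y$ and $\Theta_{Y'}$ up to a scalar. By Theorem \ref{thm:maps}(3), $f$ preserves the homological grading and shifts the quantum grading by a constant.

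A diffeomorphism as in the statement carries cross-sections to cross-sections. Invariance now follows from Theorem \ref{thm:maps}(1). For $T_K$, Proposition \ref{prop:cylinder} gives $\Theta\doteq\id$.
\end{proof}

\subsection{The blown-up tori}

\begin{proof}[Proof of Theorem \ref{thm:tori}, statements (1) and (2)]
Suppose $(X,T_K)\cong(X,T_{K'})$. The diffeomorphism preserves the orientation of $X$, since $X$ has signature $1$. Reflecting both factors of $S^1\times S^3$ replaces $K'$ by its mirror image and reverses the generator of $H^1(X)$. So we may assume that the diffeomorphism acts trivially on $H^1(X)$.

Identify the two pairs, and write $T$ for the torus, with a fixed orientation. We then have two cross-sections $Y$ and $Y'$, meeting $T$ in $K$ and $K'$, each of them standard for one of the two descriptions of $(X,T)$. The orientations of these knots do not affect their homology. By Proposition \ref{prop:cylinder}, both $\Theta_Y$ and $\Theta_{Y'}$ are nonzero multiples of the identity.

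(1) By \eqref{eq:shift}, the map $f\colon Kh(K)\to Kh(K')$ is an isomorphism over every field. The surface $\widetilde T$ is an open annulus, and each of $Y_0$ and $Y_0'$ meets it in one circle separating its ends. So the cobordism defining $f$ is an annulus. By Theorem \ref{thm:maps}(3), $f$ is induced over every field by a single integral chain map of bidegree $(0,0)$.

The cone of this chain map is a bounded complex of finitely generated free abelian groups which is acyclic over every field. It is therefore acyclic, and $Kh(K;\Z)\cong Kh(K';\Z)$.

(2) Choose lifts $A_1<A_2<A_3<\cdots$ such that the odd-numbered ones are lifts of $Y$ and the even-numbered ones are lifts of $Y'$. The normal bundle of the open annulus $\widetilde T$ is trivial. Use a trivialization to form a surface $\widetilde T^m$ consisting of $m$ parallel copies of $\widetilde T$, meeting each $A_s$ in a cable of $K$ or $K'$.

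Between two lifts of $Y$, the class of $\widetilde T^m$ has all entries equal to $\pm m$. Hence the part of $\widetilde T^m$ between any two of the $A_s$ is $m$-uniform. Theorem \ref{thm:maps} gives a sequence of homogeneous maps
\begin{equation}\label{eq:system}
Kh(A_1\cap\widetilde T^m)\to Kh(A_2\cap\widetilde T^m)\to Kh(A_3\cap\widetilde T^m)\to\cdots .
\end{equation}
Shift the gradings so that these maps preserve bidegree. Rescaling the maps does not change the colimit up to isomorphism.

Up to homotopy, a trivialization of the normal bundle of $\widetilde T$ is determined by the framing that it induces on one cross-sectional circle. So in either description of $(X,T)$, the surface $\widetilde T^m$ is isotopic, preserving the lifts of the standard cross-section, to a composite of the cobordisms $C^m$ of Proposition \ref{prop:cylinder}. By that proposition and the composition law, the odd terms of \eqref{eq:system} form a cofinal part of the system which defines the $m$-colored homology of $K$. In the same way, the even terms form a cofinal part of the system for $K'$. Both subsequences have the same colimit as \eqref{eq:system}, which proves (2).

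Taking Euler characteristics shows that $J_m(K)$ and $J_m(K')$ differ by a signed monomial. For every $0$-framed knot, $J_m$ has value $m+1$ and derivative $0$ at $q=1$. So the signed monomial is $1$.
\end{proof}

\section{The Fishtail}\label{sec:fishtail}

It remains to prove the topological statements and to pass from the tori to their exteriors.

\subsection{The exterior of the torus}

The manifold $X$ is the blow-up of $S^1\times S^3$ at a point of $S^1\times K$, taken with the non-complex orientation, and $T_K$ is the proper transform. The exceptional sphere meets $T_K$ once. In the exterior of $T_K$ it becomes a disk bounded by a meridian, whose neighborhood is a $2$-handle with framing $+1$. Removing this handle leaves $S^1\times E_K$. Thus the exterior of $T_K$ is $N_K$ with its orientation reversed. In particular, $\partial N_K$ is a circle bundle over a torus with Euler number $\pm1$.

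We use the following case of a theorem of Conway and Powell \cite[Theorem 1.10]{CP}. Let $M_0$ and $M_1$ be compact smooth oriented $4$-manifolds with fundamental group $\Z$. Suppose that their boundaries are connected, that $\pi_1(\partial M_i)\to\pi_1(M_i)$ is onto, and that $H_1(\partial M_i;\Z[t^{\pm1}])$ is a torsion module. Then an orientation-preserving homeomorphism of the boundaries, commuting with the maps to $\Z$, extends to a homeomorphism $M_0\to M_1$ whenever it is compatible with an isometry of the equivariant intersection forms.

Compatibility means that the boundary homeomorphism and the isometry agree under the identification of $H_1(\partial M_i;\Z[t^{\pm1}])$ with the cokernel of the intersection form. This identification is given by Poincar\'e duality and the exact sequence of the pair. So compatibility holds when the boundary homeomorphism extends to a homotopy equivalence.

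\begin{proposition}\label{prop:homeo}
The identification $\partial N_K=\partial N_U$ given by meridians and longitudes extends to a homeomorphism $N_K\to N_U$. Consequently there is a homeomorphism $(X,T_K)\to(X,T_U)$ which is the evident identification on tubular neighborhoods of the tori.
\end{proposition}

\begin{proof}
The meridian normally generates $\pi_1(E_K)$. So $\pi_1(N_K)=\Z$, generated by the $S^1$ factor, and the fundamental group of the boundary maps onto it. The infinite cyclic cover of $\partial N_K$ is a circle bundle over an open annulus. Its first homology is $\Z^2$, which is a torsion module over $\Z[t^{\pm1}]$.

The solid torus $E_U$ is a $K(\Z,1)$. The identification $\partial E_K=\partial E_U$ therefore extends to a map $E_K\to E_U$, which is an isomorphism on homology. Take its product with $S^1$, and extend by the identity on the $2$-handle. This gives a map $h\colon N_K\to N_U$ which extends the boundary identification and is an isomorphism on $\pi_1$.

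The universal cover of $N_K$ is $\mathbb R\times E_K$ with one $2$-handle attached for each integer. By the five lemma, $h$ is an isomorphism on the homology of the universal covers. So $h$ is a homotopy equivalence, and the theorem of Conway and Powell applies. The boundary identification extends over the tubular neighborhoods of the tori, which gives the second statement.
\end{proof}

This completes the proof of Theorem \ref{thm:tori}.

\begin{proof}[Proof of Theorem \ref{thm:fishtail}]
The first statement is contained in Proposition \ref{prop:homeo}. Suppose $N_K\cong N_{K'}$. The Seifert fibration of a circle bundle over the torus with nonzero Euler number is unique up to isotopy \cite{Wa}. We may therefore isotope the diffeomorphism so that it preserves the circle fibers on the boundary. Since $\mathrm{Diff}(S^1)$ deformation retracts to $O(2)$, we may also assume that it is linear on these fibers. It then extends over the disk bundles, preserving their zero sections. This gives a diffeomorphism $(X,T_K)\cong(X,T_{K'})$, and Theorem \ref{thm:tori} applies.
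\end{proof}

\subsection{Examples and links in the projective plane}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
Statement (1) follows because Khovanov homology detects the unknot \cite{KM}. For (2), the Jones polynomial of the square knot differs from those of the granny knot and its mirror image.

For (3), Hedden and Watson \cite{HW} show that adding full twists to the band in a nontrivial band sum of two unknots gives infinitely many knots with isomorphic knot Floer homology and pairwise distinct Khovanov homology. By Theorem \ref{thm:fishtail}, each diffeomorphism type of $N_K$ occurs for at most two members of such a family.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:links}]
Choose a point $y$ in a tubular neighborhood of $K$ but not on $K$. The circle $c=S^1\times\{y\}$ may be taken inside the tubular neighborhood of $T_K$ and away from the blow-up. Surgery along $c$, with the product framing, turns $X$ into $S^4\#\CP=\CP$. Let $\Lambda_K$ be the union of $T_K$ and the belt sphere of the surgery.

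The homeomorphism of Proposition \ref{prop:homeo} preserves $c$ and its framed neighborhood. It therefore induces a homeomorphism $(\CP,\Lambda_K)\to(\CP,\Lambda_U)$. This homeomorphism preserves the class of the torus, which generates $H_2(\CP)$. By the theorem of Perron and Quinn \cite{Pe,Qu}, it is topologically isotopic to the identity.

Conversely, a diffeomorphism $(\CP,\Lambda_K)\cong(\CP,\Lambda_{K'})$ takes the sphere to the sphere. Surgery along these spheres gives a diffeomorphism $(X,T_K)\cong(X,T_{K'})$, and Theorem \ref{thm:tori} applies.
\end{proof}

\end{document}
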